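\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,microtype}
\usepackage[margin=24mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\lc}{lc}
\DeclareMathOperator{\Newt}{Newt}
\DeclareMathOperator{\ini}{in}
\DeclareMathOperator{\width}{width}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\NN}{\mathbb N}
\newcommand{\RR}{\mathbb R}
\newcommand{\FF}{\mathbb F}
\newcommand{\cA}{\mathcal A}
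\newcommand{\cU}{\mathcal U}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\cL}{\mathcal L}
\title[Cluster monomials of LP algebras]
{Cluster monomials and positivity\\ for Laurent phenomenon algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
We prove that the cluster monomials of every Laurent phenomenon algebra are
linearly independent, and that they form a basis in finite type, as
predicted by Lam and Pylyavskyy. We attach an index to each cluster monomial
and show that it determines the monomial. In finite type the indices span
the normal fan of a simple polytope. A recursion on this fan shows that
positivity of the exchange relations implies positivity of all Laurent
expansions and structure constants. This proves the Lam--Pylyavskyy
positivity conjectures for the algebra of an arbitrary directed graph.
As a further application, we prove the Fu--Gyoda exchangeability conjecture
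for all skew-symmetrizable cluster algebras.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and main theorem}

Laurent phenomenon algebras, or LP algebras, were introduced by Lam and
Pylyavskyy \cite{LP1}. They are built from seeds and mutations, as cluster
algebras are, but the exchange binomials are replaced by arbitrary
irreducible polynomials. Every finite directed graph $\Gamma$ defines an LP
algebra $\cA_\Gamma$ of finite type \cite{LP2}. These examples already go far
beyond the Dynkin classification.

Lam and Pylyavskyy predict that the cluster monomials of an LP algebra are
linearly independent, and that they form a basis in finite type. For
$\cA_\Gamma$ they also conjecture two positivity properties, one for Laurent
expansions and one for products of cluster variables. Dantas e Moura,
Telekicherla Kandalam and Woodruff \cite{DTW} prove the basis property for
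$\cA_\Gamma$, and positivity of products when $\Gamma$ is a bidirected tree.
Banaian, Chepuri, Kelley and Zhang \cite{BCKZ} prove Laurent positivity for
the rooted clusters of a tree. These arguments use the combinatorics of the
graph.

For cluster algebras, linear independence is proved in \cite{CKLP} by
categorification and in \cite{GHKK} by scattering diagrams. Neither tool is
available for a general LP algebra, which does not even have an exchange
matrix. As far as we know, the general statements, and both positivity
conjectures for general graphs, have remained open. We prove them here.

Let $S$ be a unique factorization domain of characteristic zero. Cluster
variables of an LP algebra over $S$ are defined up to units of $S$, and we
fix one representative of each. We put $\NN=\{0,1,2,\ldots\}$, and all
subsemirings contain $0$ and $1$.

\begin{theorem}[Corollary \ref{cor:independent}, Theorems \ref{thm:basis},
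\ref{thm:polytope} and \ref{thm:positive}]\label{thm:main}
Let $\cA$ be an LP algebra over $S$.
\begin{enumerate}
\item The cluster monomials of $\cA$ are linearly independent over $S$.
\item If $\cA$ has finite type, then they form an $S$-basis of $\cA$, and
$\cA$ is the intersection of the Laurent rings of its clusters. The cluster
complex is the boundary complex of a simplicial polytope.
\item Suppose that $\cA$ has finite type and that all its exchange relations
have coefficients in a subsemiring $S_+\subseteq S$. Then so does the Laurent
expansion of every cluster monomial in every cluster. The structure constants
of the basis also lie in $S_+$.
\end{enumerate}
\end{theorem}

\begin{theorem}[Corollary \ref{cor:graph}]\label{thm:main-graph}
Let $\Gamma$ be a directed graph on $n$ vertices, without loops or multiple
arrows. Every cluster variable of $\cA_\Gamma$ is a Laurent polynomial in every
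cluster with coefficients in $\NN[A_1,\ldots,A_n]$. Every product of cluster
variables is an $\NN[A_1,\ldots,A_n]$-linear combination of cluster monomials.
\end{theorem}

The polytope in Theorem~\ref{thm:main}(2) was known for cluster algebras
\cite{CFZ} and for graph LP algebras \cite{DMWXYY}. We make no claim about
positivity in infinite type.

The method resembles two steps in Wu's proof of the Fraser--Sherman-Bennett
conjecture \cite{Wu}. In \cite[\S3.9]{Wu}, two pointed Laurent expansions are
compared in both directions to show that their indices agree. The theorem of
Dehy and Keller \cite{DK}, that a rigid object is determined by its index,
then identifies the objects. In \cite[\S4.2]{Wu}, a weak invariant is carried
along a path of elementary moves, and the strong hypothesis is used only at
the end of the path. Our argument has analogues of both, without a category.

Our invariant is the set of valuations that are monomial in a cluster. It is
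unchanged by mutation. This is the usual identification of tropical points
with valuations; see \cite{FG,GHK}. Now let $m$ and $m'$ be cluster monomials
of clusters $t$ and $t'$, and suppose that $m$ occurs in the expansion of $m'$
in $t$. Then
\[
v(m')\le v(m)\qquad\text{for every monomial valuation }v.
\]
Read in the cluster $t'$, the same inequalities say that $m'$ is the only term
in the expansion of $m$. Hence $m=m'$. The Laurent phenomenon is used only at
$t$ and $t'$. This gives linear independence. It also shows that a cluster
monomial is determined by its leading exponent, which we call its index.

In finite type the indices form a complete fan, and a sum of valuations gives a
strictly convex function on it. A Laurent coefficient with a negative exponent
is a positive combination of coefficients in an adjacent cluster. The convex
function forces this recursion to stop, and it stops only at coefficients equal
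to $0$ or $1$. The recursion is modelled on the broken lines of \cite{GHKK}.
For $\cA_\Gamma$, Gaussian elimination shows that the exchange relations are
positive.

Finally we return to cluster algebras. The criterion used in
\cite[\S3.10]{Wu} says that the compatibility degree $(x\Vert z)$ of Fu and
Gyoda vanishes exactly when $x$ and $z$ share a cluster. Fu and Gyoda
conjecture that degree one detects exchange pairs. They prove this in rank two,
in the acyclic skew-symmetric case, and for cluster algebras from weighted
projective lines and marked surfaces \cite{FuGyoda}. Carrying initial forms
along a mutation path gives the general case.

\begin{theorem}[Theorem \ref{thm:exchange}]\label{thm:main-exchange}
Two cluster variables $x,z$ of a skew-symmetrizable cluster algebra are
exchangeable if and only if $(x\Vert z)=(z\Vert x)=1$.
\end{theorem}

Section~2 fixes the definitions and states the conjectures. Section~3 treats
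arbitrary LP algebras. Section~4 treats finite type, first in general and then
for graphs. Section~5 proves Theorem~\ref{thm:main-exchange}.

\section{Laurent phenomenon algebras}

Put $K=\operatorname{Frac}S$ and $[n]=\{1,\ldots,n\}$, where $n\ge1$. Let
$\FF$ be a field of rational functions in $n$ variables over $K$. For a free
generating set $t=\{x_1,\ldots,x_n\}$ of $\FF$, write
\[
\cL_t=S[x_1^{\pm1},\ldots,x_n^{\pm1}],\qquad
x^a=\prod_i x_i^{a_i}\quad(a\in\ZZ^n).
\]
For $f\in\cL_t$, let $[x^a]_tf\in S$ be the coefficient of $x^a$, and let
$\Newt_t(f)\subseteq\RR^n$ be the Newton polytope.

\subsection{Seeds, exchanges, and Laurent patterns}

\begin{definition}[Exchange]
Two free generating sets $t=\{x_1,\ldots,x_n\}$ and $t'$ are related by an
\emph{exchange at $x_j$} if $t'=(t\setminus\{x_j\})\cup\{x_j'\}$ and
\begin{equation}\label{eq:exchange}
x_jx_j'=E,
\end{equation}
where $E$ is a nonzero nonunit of $S[x_i^{\pm1}:i\ne j]$. We call $E$ the
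\emph{exchange Laurent polynomial}.
\end{definition}

\begin{definition}[Laurent pattern]\label{def:pattern}
A \emph{Laurent pattern} is a nonempty set $\cT$ of free generating sets of
$\FF$, called \emph{clusters}, with the following properties. The elements of
clusters are called \emph{cluster variables}.
\begin{enumerate}
\item For each $t\in\cT$ and $x_j\in t$, some cluster is related to $t$ by an
exchange at $x_j$.
\item Any two clusters are joined by a finite sequence of exchanges in $\cT$.
\item Every cluster variable lies in $\cU=\bigcap_{t\in\cT}\cL_t$.
\item No two distinct cluster variables differ by a unit of $S$.
\end{enumerate}
Let $\cA\subseteq\cU$ be the $S$-algebra generated by the cluster variables. A
\emph{cluster monomial} is an element $x^a$, with $a\in\NN^n$, for some
cluster. The pattern has \emph{finite type} if $\cT$ is finite. The
\emph{cluster complex} is the simplicial complex whose facets are the clusters.
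\end{definition}

An LP seed \cite[\S2]{LP1} consists of a free generating set and irreducible
polynomials $F_1,\ldots,F_n$ in $S[x_1,\ldots,x_n]$. No $F_j$ is divisible by
a variable, and $F_j$ does not involve $x_j$. Mutation at $j$ replaces $x_j$ by
$\widehat F_j/x_j$, where $\widehat F_j$ is $F_j$ divided by a specified
monomial in the other variables. Thus it is an exchange with $E=\widehat F_j$.
We shall not need the rule for mutating the $F_i$. By
\cite[Theorem~5.1]{LP1}, every cluster variable is a Laurent polynomial over
$S$ in every cluster. Hence, once representatives are fixed, the clusters of an
LP algebra form a Laurent pattern.

Cluster algebras of geometric type also give Laurent patterns, with $S$ the
ring of integral Laurent polynomials in the frozen variables.

\begin{example}\label{ex:triangle}
Let $S=\ZZ[P]$, $n=2$ and $F_1=F_2=P$. Then $\widehat F_1=P/x_2$ and
$\widehat F_2=P/x_1$. There are three cluster variables, with $x_1x_2x_3=P$,
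and any two of them form a cluster. So an exchange Laurent polynomial may have
a single term, and pairwise compatible variables need not share a cluster.
\end{example}

\begin{lemma}\label{lem:slices}
Let $t,t'$ be related by \eqref{eq:exchange}, and let $f\in\cL_t\cap\cL_{t'}$.
Write
\[
f=\sum_{k\in\ZZ}f_k\,x_j^k=\sum_{k\in\ZZ}f_k'\,(x_j')^k,
\qquad f_k,f_k'\in S[x_i^{\pm1}:i\ne j].
\]
Then $f_{-k}=E^kf_k'$ for all $k$. In particular, if $f=\varepsilon x^a$ with
$\varepsilon\in S^\times$, then $a_j\ge0$.
\end{lemma}

\begin{proof}
Substitute $x_j'=E/x_j$ and compare powers of $x_j$. If $f=\varepsilon x^a$ and
$a_j<0$, then $E$ divides the unit $f_{a_j}$, which is impossible.
\end{proof}

\subsection{Graph LP algebras}\label{subsec:graph}

Let $\Gamma$ be a directed graph on $[n]$, without loops or multiple arrows.
Opposite arrows are allowed. Put $S=\ZZ[A_1,\ldots,A_n]$. The algebra
$\cA_\Gamma$ has initial cluster $\{X_1,\ldots,X_n\}$ and exchange polynomials
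$F_i=A_i+\sum_{i\to j}X_j$. Define an $n\times n$ matrix $N$ by
\[
N_{ii}=F_i/X_i,\qquad N_{ij}=-1\ \text{ if }i\to j,\qquad
N_{ij}=0\ \text{ otherwise}.
\]
For $J\subseteq[n]$, let $Y_J$ be the principal minor of $N$ on $J$, with
$Y_\varnothing=1$. By the \emph{components} of $J$ we mean the strongly
connected components of the induced subgraph. Block triangularity gives
\begin{equation}\label{eq:components}
Y_J=\prod_{I\text{ a component of }J}Y_I.
\end{equation}

Let $\mathbf s=(s_1,\ldots,s_r)$ be a sequence of distinct vertices, where
$0\le r\le n$. Put $J_a=\{s_1,\ldots,s_a\}$, and let $I_a$ be the component of
$J_a$ containing $s_a$. The collections $\{I_1,\ldots,I_r\}$ obtained in this
way are the maximal nested collections on the subsets $J_r$ of $[n]$.

\begin{theorem}[Lam--Pylyavskyy {\cite[Theorem~1.1]{LP2}}]\label{thm:LP-graph}
The clusters of $\cA_\Gamma$ are the sets
\[
t(\mathbf s)=\{Y_{I_1},\ldots,Y_{I_r}\}\cup\{X_i:i\notin J_r\}.
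\]
In particular, $\cA_\Gamma$ has finite type.
\end{theorem}

We always use the representatives $X_i$ and $Y_I$.

\subsection{The Lam--Pylyavskyy conjectures}

The first statement below is formulated as an expectation in the introduction
of \cite{LP1}. For the second, see \cite[\S7]{LP2} and the accounts in
\cite{BCKZ,DTW}.

\begin{conjecture}\label{conj:basis}
The cluster monomials of an LP algebra are linearly independent. In finite type
they form a basis.
\end{conjecture}

\begin{conjecture}\label{conj:positive}
In $\cA_\Gamma$, the expansion of a cluster variable in any cluster has
coefficients in $\NN[A_1,\ldots,A_n]$. So does the expansion of any product of
cluster variables in cluster monomials.
\end{conjecture}

\section{Monomial valuations and indices}

Throughout this section, $\cT$ is an arbitrary Laurent pattern.

\subsection{Monomial valuations}

For a cluster $t$ and $w\in\RR^n$, let $v_{t,w}:\FF^\times\to\RR$ be the
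valuation determined by
\[
v_{t,w}\Bigl(\sum_a c_ax^a\Bigr)=\min\{\langle w,a\rangle:c_a\ne0\}
\qquad(c_a\in K).
\]
Put $\cV_t=\{v_{t,w}:w\in\RR^n\}$.

\begin{lemma}\label{lem:valuations}
The set $\cV_t$ does not depend on $t$.
\end{lemma}

\begin{proof}
By Definition~\ref{def:pattern}(2) and symmetry, it is enough to prove
$\cV_t\subseteq\cV_{t'}$ when $t,t'$ are related by \eqref{eq:exchange}. Let
$v\in\cV_t$, and let $f=\sum_kf_k'(x_j')^k$ be nonzero, with
$f_k'\in K[x_i^{\pm1}:i\ne j]$. For large $e$,
\[
E^ef=\sum_k f_k'E^{e+k}x_j^{-k}
\]
is a Laurent polynomial in $t$. Its summands have disjoint supports. Therefore
\[
v(f)=\min_k\bigl(v(f_k')+k\,v(E)-k\,v(x_j)\bigr)
=\min_k\bigl(v(f_k')+k\,v(x_j')\bigr).
\]
Each $v(f_k')$ is the minimum of $v$ over the terms of $f_k'$. Thus $v(f)$ is
the minimum of $v$ over the terms of $f$ in $t'$, and $v\in\cV_{t'}$.
\end{proof}

We denote this common set by $\cV$.

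\subsection{Recovering a cluster monomial from one term}

For cluster algebras, the next theorem is a form of the proper Laurent monomial
property, which is also the route to linear independence in \cite{CKLP}.

\begin{theorem}\label{thm:recovery}
Let $m=x^a$ be a cluster monomial of $t$, and let $m'$ be a cluster monomial of
$t'$. If $a\in\Newt_t(m')$, then $m$ and $m'$ are the same product of cluster
variables.
\end{theorem}

\begin{proof}
The hypothesis gives $v(m')\le v(m)$ for all $v\in\cV_t$, and hence for all
$v\in\cV_{t'}$ by Lemma~\ref{lem:valuations}. Let $b$ be the exponent of $m'$
in $t'$. Since $m\in\cL_{t'}$, every exponent $c$ occurring in the expansion of
$m$ in $t'$ satisfies
\[
\langle w,b\rangle\le\langle w,c\rangle\qquad\text{for all }w\in\RR^n.
\]
So $c=b$, and $m=\varepsilon m'$ for some $\varepsilon\in S$. As
$m'=\varepsilon^{-1}x^a$ lies in $\cL_t$, we have $\varepsilon\in S^\times$.

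It remains to compare the factors. Let $z\in t'$ occur in $m'$. It divides the
unit $m'$ in $\cL_t$, so $z=\varepsilon_zx^{c}$ with $\varepsilon_z\in S^\times$
and $c\ne0$. By Lemma~\ref{lem:slices}, $c\in\NN^n$. This holds for every
factor of $m'$, so $c_i>0$ only if $x_i$ occurs in $m$. By symmetry, each such
$x_i$ is a unit times a monomial in $t'$ of positive total degree. Since $z$ has
total degree one in $t'$, the vector $c$ is a standard basis vector. By
Definition~\ref{def:pattern}(4), $z\in t$. Thus $m$ and $m'$ are proportional
monomials in $t$, and their exponents agree.
\end{proof}

\begin{corollary}\label{cor:independent}
If $m$ is a cluster monomial of $t$ and $m'$ is any cluster monomial, then
\begin{equation}\label{eq:dual}
[m]_t\,m'=\delta_{m,m'}.
\end{equation}
Consequently, the cluster monomials are linearly independent over $S$.
\end{corollary}

\begin{proof}
Equation \eqref{eq:dual} follows from Theorem~\ref{thm:recovery}. Applying
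$[m]_t$ to a linear relation shows that the coefficient of $m$ in it is zero.
\end{proof}

\subsection{The index fan}

Fix a cluster $t_0$ and a vector $w_0\in\RR^n$ whose entries are linearly
independent over $\mathbb Q$. Put $v_0=v_{t_0,w_0}$.

\begin{definition}[Index]
A nonzero Laurent polynomial $f$ in $t_0$ has a unique term on which $v_0$ is
least. Its exponent is the \emph{index} $\ind f$, and its coefficient is
denoted by $\lc f$. These extend to homomorphisms
\[
\ind:\FF^\times\to\ZZ^n,\qquad \lc:\FF^\times\to K^\times.
\]
For a cluster $t$, let $\sigma_t\subseteq\RR^n$ be the cone spanned by the
indices of its variables.
\end{definition}

We have $v_0(f)=\langle w_0,\ind f\rangle$, so $v_0(f)$ and $\ind f$ determine
each other.

\begin{proposition}\label{prop:fan}
\leavevmode
\begin{enumerate}
\item For each cluster $t$, the indices of its variables form a basis of
$\ZZ^n$. A nonzero $f\in\cL_t$ has a unique term on which $v_0$ is least. This
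\emph{leading term} has the same $\ind$ and $\lc$ as $f$.
\item A cluster monomial is determined by its index.
\item The cone $\sigma_t\cap\sigma_{t'}$ is spanned by the indices of
$t\cap t'$. Hence the cones $\sigma_t$ and their faces form a simplicial fan
realizing the cluster complex.
\item Any $n-1$ variables of a cluster lie in exactly two clusters.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Since $v_0\in\cV_t$, its value group is generated by its values on $t$.
So the $n$ indices generate $\ZZ^n$ and form a basis. Distinct Laurent
monomials in $t$ therefore have distinct values. The difference between $f$ and
its leading term has larger value than $f$, which proves the last claim.

(2) Let $m$ be a cluster monomial of $t$, and suppose that $\ind m'=\ind m$.
By (1), the leading term of $m'$ in $t$ is a multiple of $m$. Now apply
\eqref{eq:dual}.

(3) The intersection is a rational polyhedral cone, so it is spanned by its
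lattice points. By (1), such a point is the index of a cluster monomial of $t$
and of one of $t'$. By (2) and Theorem~\ref{thm:recovery}, they are the same
product of variables in $t\cap t'$.

(4) There are at least two by Definition~\ref{def:pattern}(1). By (3), the
cones of any two lie on opposite sides of the hyperplane spanned by the $n-1$
indices. So there are at most two.
\end{proof}

By (4), the exchange at $x_j\in t$ and its Laurent polynomial $E$ are determined
by $t$ and $x_j$; compare \cite{DuLi}. If $c_px^p$ is the leading term of $E$,
then \eqref{eq:exchange} gives the wall relation
\begin{equation}\label{eq:wall}
\ind x_j+\ind x_j'=\sum_{i\ne j}p_i\ind x_i.
\end{equation}

\begin{example}
In Example~\ref{ex:triangle}, take $t_0=\{x_1,x_2\}$. The indices are $(1,0)$,
$(0,1)$ and $(-1,-1)$, and the fan is that of $\mathbb P^2$. Unlike $g$-vectors,
the indices of a cluster need not be sign-coherent.
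\end{example}

\section{Finite type and the main result}

In this section, $\cT$ is a Laurent pattern of finite type.

\subsection{The basis of cluster monomials}

\begin{lemma}\label{lem:complete}
The index fan is complete. Every element of $\ZZ^n$ is the index of a cluster
monomial.
\end{lemma}

\begin{proof}
The support of the fan is closed, because there are finitely many cones. Let $Z$
be the union of its cones of codimension at least two. By
Proposition~\ref{prop:fan}, every wall has a maximal cone on each side. For
$n=1$ this proves completeness. For $n\ge2$ it shows that the support meets the
connected dense set $\RR^n\setminus Z$ in a nonempty open and closed subset. So
the support is $\RR^n$. The second claim follows from
Proposition~\ref{prop:fan}(1).
\end{proof}

\begin{theorem}\label{thm:basis}
The cluster monomials form an $S$-basis of $\cU$. In particular, $\cA=\cU$.
\end{theorem}

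\begin{proof}
By Corollary~\ref{cor:independent}, we only have to show that they span. Fix a
nonzero $z\in\cU$, and consider the $S$-module
\[
\cU_z=\{f\in\cU:v(f)\ge v(z)\text{ for all }v\in\cV\},
\]
where $v(0)=\infty$. For $f\in\cU_z$ we have
$\Newt_{t_0}(f)\subseteq\Newt_{t_0}(z)$. Thus $v_0$ takes finitely many values
on $\cU_z$.

Let $f\in\cU_z$ be nonzero. By Lemma~\ref{lem:complete}, there is a cluster
monomial $m$, of some cluster $t$, with $\ind m=\ind f$. The leading term of $f$
in $t$ is then $cm$ for some nonzero $c\in S$. Since it is a term of $f$ and
$\cV=\cV_t$, we have $v(m)\ge v(f)$ for all $v\in\cV$. Hence
\[
f-cm\in\cU_z,\qquad v_0(f-cm)>v_0(f).
\]
Starting with $f=z$, we reach zero after finitely many such subtractions.
\end{proof}

\subsection{A strictly convex function}

\begin{lemma}\label{lem:height}
There is a homomorphism $h:\FF^\times\to\RR$ such that
\begin{equation}\label{eq:height}
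h(E)>h(x^p)
\end{equation}
for every exchange Laurent polynomial $E$, where $c_px^p$ is its leading term.
\end{lemma}

\begin{proof}
There are finitely many exchanges. If $E$ has at least two terms, then some
$v\in\cV$ satisfies $v(E)<v(x^p)$. Choose one for each such exchange, and let $V$
be the resulting finite set. Let $\lambda:K^\times\to\ZZ$ be the homomorphism
which is $0$ on $S^\times$ and $1$ on every irreducible element of $S$. Put
\[
h(f)=\lambda(\lc f)-\sum_{v\in V}v(f).
\]
By Proposition~\ref{prop:fan}(1), $\lc E=c_p\lc(x^p)$. Therefore
\[
h(E)-h(x^p)=\lambda(c_p)+\sum_{v\in V}\bigl(v(x^p)-v(E)\bigr).
\]
Every summand is nonnegative. If $E$ has at least two terms, then the sum over
$V$ is positive. Otherwise $E=c_px^p$ is a nonunit, and $\lambda(c_p)>0$.
\end{proof}

\begin{theorem}\label{thm:polytope}
The index fan is the normal fan of the simple polytope
\[
\{\xi\in\RR^n:\langle\xi,\ind x\rangle\le h(x)
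\text{ for every cluster variable }x\}.
\]
The cluster complex is the boundary complex of its dual.
\end{theorem}

\begin{proof}
We use \cite[Lemma~2.1]{CFZ}. Given a complete simplicial fan and a function on
its ray generators, write the linear relation across each wall with positive
coefficients on the two generators outside the wall. The function is the support
function of a simple polytope with that normal fan if and only if it takes a
positive value on each of these relations. For \eqref{eq:wall}, this value is
\[
h(x_j)+h(x_j')-\sum_{i\ne j}p_ih(x_i)=h(E)-h(x^p)>0.
\qedhere
\]
\end{proof}

\subsection{Positivity}

\begin{theorem}\label{thm:positive}
Suppose that all exchange Laurent polynomials have coefficients in a subsemiring
$S_+\subseteq S$. For $z\in\cA$, the following are equivalent.
\begin{enumerate}
\item The element $z$ is an $S_+$-linear combination of cluster monomials.
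\item The expansion of $z$ in every cluster has coefficients in $S_+$.
\end{enumerate}
Every product of cluster variables satisfies these conditions.
\end{theorem}

\begin{proof}
We first prove (2) for a cluster monomial $m$. Consider the pairs $(t,x^a)$,
where $x^a$ is a Laurent monomial in $t$ and $[x^a]_tm\ne0$. There are finitely
many. We prove that $[x^a]_tm\in S_+$ by induction on
\begin{equation}\label{eq:potential}
\bigl(v_0(x^a),\,-h(x^a)\bigr)\in\RR^2,
\end{equation}
in the lexicographic order.

If $a\in\NN^n$, then $[x^a]_tm=1$ by \eqref{eq:dual}. Otherwise choose $j$ with
$a_j=-k<0$. Let $t'$ be obtained from $t$ by the exchange at $x_j$, and write
\[
E^k=\sum_q e_qx^q,\qquad e_q\in S_+.
\]
For each $q$ with $e_q\ne0$, put
\[
u_q=x^a\,\frac{E^k}{x^q}=(x_j')^k\prod_{i\ne j}x_i^{a_i-q_i}.
\]
This is a Laurent monomial in $t'$. Lemma~\ref{lem:slices} gives
\begin{equation}\label{eq:recursion}
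[x^a]_t\,m=\sum_q e_q\,[u_q]_{t'}\,m.
\end{equation}

We compare \eqref{eq:potential} for $u_q$ and $x^a$. Since $x^q$ occurs in $E^k$,
\[
v_0(u_q)-v_0(x^a)=v_0(E^k)-v_0(x^q)\le0.
\]
Equality holds only for $q=kp$, where $c_px^p$ is the leading term of $E$. In
that case
\[
h(u_q)-h(x^a)=k\bigl(h(E)-h(x^p)\bigr)>0
\]
by \eqref{eq:height}. So \eqref{eq:potential} is strictly smaller for every
$u_q$. By induction, each $[u_q]_{t'}m$ lies in $S_+$, and then so does
$[x^a]_tm$.

It follows that (1) implies (2), and that every product of cluster variables
satisfies (2). Conversely, write $z=\sum_mc_mm$ using Theorem~\ref{thm:basis}.
If $m$ is a cluster monomial of $t$, then $c_m=[m]_tz$ by \eqref{eq:dual}. Hence
(2) implies (1).
\end{proof}

This completes the proof of Theorem~\ref{thm:main}, and hence of
Conjecture~\ref{conj:basis}.

\begin{remark}
For skew-symmetric cluster algebras of finite type, the equivalence in
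Theorem~\ref{thm:positive} is due to Cerulli Irelli \cite{Cerulli}. Identity
\eqref{eq:recursion} holds in every Laurent pattern. Finite type is needed to
ensure that the recursion stops.
\end{remark}

\subsection{The graph case}

We use the notation of Section~\ref{subsec:graph}, and put
$S_+=\NN[A_1,\ldots,A_n]$. We abbreviate $J\cup\{i\}$ to $Ji$. The relations
\eqref{eq:XY} and \eqref{eq:YY} below appear in \cite[\S4]{LP2} as sums over
paths. We derive them in a form that shows their positivity in the variables of
a cluster.

\begin{proposition}\label{prop:graph}
Every exchange Laurent polynomial of $\cA_\Gamma$ has coefficients in $S_+$.
\end{proposition}

\begin{proof}
Each $Y_J$ is a product of cluster variables by \eqref{eq:components}, so it is
nonzero. Let $N^J$ be the Schur complement of the principal submatrix on $J$. Its
rows and columns are indexed by $[n]\setminus J$, and $N^J_{ii}=Y_{Ji}/Y_J$. Put
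\[
w^J_{ij}=-N^J_{ij}\quad(i\ne j),\qquad
A_i^J=\sum_{j\notin J}N^J_{ij}X_j.
\]
Then $w^\varnothing_{ij}\in\{0,1\}$ and $A_i^\varnothing=A_i$. One step of
Gaussian elimination gives
\begin{equation}\label{eq:gauss}
w^{Jk}_{ij}=w^J_{ij}+w^J_{ik}w^J_{kj}\frac{Y_J}{Y_{Jk}},
\qquad
A^{Jk}_i=A^J_i+w^J_{ik}A^J_k\frac{Y_J}{Y_{Jk}}.
\end{equation}

Fix $\mathbf s=(s_1,\ldots,s_r)$. A component of $J_a$ whose last element is
$s_b$ equals $I_b$. Hence $Y_{J_a}$ is $Y_{I_a}$ times a monomial in
$Y_{I_1},\ldots,Y_{I_{a-1}}$. Induction using \eqref{eq:gauss} now gives
\begin{equation}\label{eq:wpositive}
w^{J_a}_{ij},\ A^{J_a}_i\in S_+[Y_{I_1}^{\pm1},\ldots,Y_{I_a}^{\pm1}].
\end{equation}
By Proposition~\ref{prop:fan}(4), two clusters that differ in one variable are
related by the exchange at that variable. We consider two such pairs.

First let $J=J_r$ and $i\notin J$. Let $I$ be the component of $Ji$ containing
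$i$. The cluster $t(s_1,\ldots,s_r,i)$ is obtained from $t(\mathbf s)$ by
replacing $X_i$ with $Y_I$. The definition of $A_i^J$ reads
\begin{equation}\label{eq:XY}
X_i\,Y_{Ji}=Y_J\Bigl(A_i^J+\sum_{j\notin Ji}w^J_{ij}X_j\Bigr).
\end{equation}
Both $Y_J$ and $Y_{Ji}/Y_I$ are monomials in the common variables of the two
clusters. By \eqref{eq:wpositive}, $X_iY_I$ is a Laurent polynomial in these
variables with coefficients in $S_+$.

Next suppose that $a<r$ and $s_a\in I_{a+1}$. Put $J=J_{a-1}$, $i=s_a$ and
$j=s_{a+1}$. Let $I'$ be the component of $Jj$ containing $j$. Interchanging $i$
and $j$ in $\mathbf s$ replaces $Y_{I_a}$ by $Y_{I'}$ and keeps the other
variables. The principal minor of $N^J$ on $\{i,j\}$ is $Y_{Jij}/Y_J$, so
\begin{equation}\label{eq:YY}
Y_{Ji}\,Y_{Jj}=Y_J\,Y_{Jij}+Y_J^2\,w^J_{ij}w^J_{ji}.
\end{equation}
The components of $Jij$ are $I_{a+1}$ and some of the $I_b$ with $b<a$. Thus
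$Y_J$, $Y_{Jij}$, $Y_{Ji}/Y_{I_a}$ and $Y_{Jj}/Y_{I'}$ are monomials in the
common variables. By \eqref{eq:wpositive}, $Y_{I_a}Y_{I'}$ is a Laurent polynomial
in these variables with coefficients in $S_+$.

Finally, every exchange has one of these forms. This is clear for an exchange at
$X_i$. Consider the exchange at $Y_{I_a}$. If $a<r$ and $s_a\notin I_{a+1}$, then
$I_a$ and $I_{a+1}$ are distinct components of $J_{a+1}$. Interchanging $s_a$ and
$s_{a+1}$ then changes neither the cluster nor the set attached to either
vertex. We may therefore move $s_a$ to the right until it is last, or until it
belongs to the set attached to its successor. These are the two cases above.
\end{proof}

\begin{corollary}\label{cor:graph}
Conjecture~\ref{conj:positive} holds for every $\Gamma$.
\end{corollary}

\begin{proof}
By Theorem~\ref{thm:LP-graph} and Proposition~\ref{prop:graph}, we may apply
Theorem~\ref{thm:positive}.
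\end{proof}

\section{Exchange pairs in cluster algebras}

\subsection{The compatibility degree as a width}

Let $\cA$ be a skew-symmetrizable cluster algebra of rank $n$. Its cluster
complex does not depend on the coefficients \cite{Nakanishi}, so we use principal
coefficients at some seed. Let $x_{n+1},\ldots,x_{2n}$ be the frozen variables,
and put $S=\ZZ[x_{n+1}^{\pm1},\ldots,x_{2n}^{\pm1}]$. In this section, a
\emph{Laurent monomial} in a seed may involve the frozen variables, and has
coefficient $1$.

For a seed $s$, let $\widehat y_{j;s}$ be the Laurent monomial whose exponent is
the $j$-th column of the extended exchange matrix. This matrix has an integral
left inverse, since mutation multiplies it on both sides by unimodular matrices.
So the $\widehat y_{j;s}$ are algebraically independent, and their exponents are
primitive vectors. We use three known results.
\begin{enumerate}
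\item[(a)] Every cluster variable $z$ is a Laurent monomial in $s$ times
$F_{z,s}(\widehat y_{1;s},\ldots,\widehat y_{n;s})$ \cite[Corollary~6.3]{FZIV}.
The $F$-polynomial $F_{z,s}$ has constant term $1$ and nonnegative coefficients
\cite{GHKK}.
\item[(b)] If $x=x_{k;s}$, then $(x\Vert z)=\deg_{y_k}F_{z,s}$ does not depend on
the seed $s$ containing $x$. It vanishes if and only if $x$ and $z$ share a
cluster. A set of variables with pairwise vanishing degrees lies in one cluster
\cite[Theorems~3.3 and~4.18]{FuGyoda}.
\item[(c)] The ambient field has a Poisson bracket which is log-canonical in
every extended cluster. There are positive integers $d_j$ such that, in every
seed,
\begin{equation}\label{eq:poisson}
\{\widehat y_{j;s},x_{i;s}\}=\delta_{ij}\,d_j\,\widehat y_{j;s}\,x_{i;s}
\qquad(1\le j\le n,\ 1\le i\le2n);
\end{equation}
see \cite{GSV} and \cite[\S3]{BZ}.
\end{enumerate}

Let $x=x_{k;t}$. We call $f$ \emph{$x$-homogeneous of degree $\delta$} if
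$\{f,x\}=d_k\delta fx$. This grades the Laurent ring of every seed containing
$x$ by $\mathbb Q$. The homogeneous components of an element of $\cA$ are the
same in all these rings. By \eqref{eq:poisson}, $\widehat y_{j;t}$ has degree
$\delta_{jk}$.

For a nonzero Laurent polynomial $f$, let $\width_x f$ be the difference between
its highest and lowest degrees. It is additive on products, and (a) gives
\begin{equation}\label{eq:width}
\width_x z=(x\Vert z)
\end{equation}
for every cluster variable $z$. By (b), the normalization of the grading
therefore does not depend on $t$.

\subsection{Extreme components}

The next lemma is a form of Qin's theorem on freezing operators \cite{Qin}; see
also \cite{Muller,CaoLi}. We include a direct proof, which follows initial forms
along a mutation path.

\begin{lemma}\label{lem:extreme}
Let $x,z$ be cluster variables. Each of the lowest and highest $x$-homogeneous
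components of $z$ has the form $\varepsilon x^aM$. Here $\varepsilon$ is a frozen
Laurent monomial, $a\in\ZZ$, and $M$ is a cluster monomial in the other variables
of some cluster containing $x$.
\end{lemma}

\begin{proof}
Write $\ini f$ for the lowest component, extended multiplicatively to fractions.
The proof for the highest component is identical. For a seed $s$, put
$w_i=\ini x_{i;s}$ for $i\in[n]$. We claim that there is a seed $u$, with
$u_k=x$, such that $w_1,\ldots,w_n$ and the frozen variables form a basis of the
group of Laurent monomials in $u$.

Suppose that the claim holds for $s$. Let $P_{il}$ be the exponent of $u_l$ in
$w_i$, for $i,l\in[n]$. The matrix $P$ is invertible. For $l\ne k$, the seed
$\mu_lu$ contains $x$, so the homogeneous component $w_i$ lies in its Laurent
ring. Lemma~\ref{lem:slices} gives
\begin{equation}\label{eq:P}
P_{il}\ge0\qquad(l\ne k).
\end{equation}
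Thus the claim implies the lemma.

The claim holds for $s=t$, with $u=t$. Assume it for $s$, and consider $\mu_js$.
Let $w_j'$ be the lowest component of the new variable, and put
$\eta=\ini\widehat y_{j;s}$. This is a primitive Laurent monomial in the frozen
variables and the $w_i$ with $i\ne j$. If $\deg\eta\ne0$, then $w_jw_j'$ is a
Laurent monomial in the same elements, and we keep $u$.

Suppose that $\deg\eta=0$. Then
\[
w_jw_j'=q\,(1+\eta),
\]
where $q$ is a Laurent monomial in the frozen variables and the $w_i$ with
$i\ne j$. So $w=\{w_1,\ldots,w_n\}$ and $w'=(w\setminus\{w_j\})\cup\{w_j'\}$ are
related by an exchange. The elements of $w'$ and the frozen variables are
algebraically independent. Hence $\ini$ sends every nonzero Laurent polynomial in
$\mu_js$ into $\cL_{w'}$. In particular, $u_l=\ini u_l$ lies in $\cL_{w'}$. Let
$a_l$ be the exponent of $w_j$ in $u_l$. By Lemma~\ref{lem:slices}, $a_l\ge0$.

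The bracket is homogeneous of degree zero. Taking lowest components in the
log-canonical relations of $s$, we obtain \eqref{eq:poisson} for $\eta$, the $w_i$
and the frozen variables. It follows that $\{\eta,u_l\}=d_ja_l\,\eta u_l$. Since
$\deg\eta=0$ and $u_k=x$, we get $a_k=0$. The exponent of $w_j$ in $w_i$ is
therefore
\[
\delta_{ij}=\sum_{l\ne k}P_{il}a_l,
\]
and all summands are nonnegative by \eqref{eq:P}. If $a_l>0$, then column $l$ of
$P$ is supported in row $j$. As $P$ is invertible, there is exactly one such $l$,
and $P_{jl}=1$.

Thus $u_l$ occurs in $w_j$ with exponent one. It occurs neither in the other
$w_i$ nor in $\eta$ or $q$. So $w_j'$ is $(1+\eta)/u_l$ times a Laurent monomial
free of $u_l$. Since $w_j'$ lies in the Laurent ring of $\mu_lu$,
Lemma~\ref{lem:slices} shows that $1+\widehat y_{l;u}$ divides $1+\eta$. The
latter is irreducible because $\eta$ is primitive, so the two differ by a Laurent
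monomial. Hence $w_j'$ is the new variable of $\mu_lu$ times a Laurent monomial
free of $u_l$. The claim holds for $\mu_js$ with the seed $\mu_lu$.
\end{proof}

\subsection{The exchangeability theorem}

Two distinct cluster variables $x,z$ are \emph{exchangeable} if there is a set
$C$ of $n-1$ cluster variables such that $C\cup\{x\}$ and $C\cup\{z\}$ are
clusters. By Proposition~\ref{prop:fan}(4), these clusters are then related by a
mutation.

\begin{theorem}\label{thm:exchange}
The variables $x,z$ are exchangeable if and only if $(x\Vert z)=(z\Vert x)=1$.
\end{theorem}

\begin{proof}
If $z$ is obtained by mutating $x=x_{k;t}$, then $F_{z,t}=1+y_k$. This and the
symmetric statement prove one implication.

Suppose that both degrees are one. In a seed containing $x$, the degrees of the
terms of $z$ differ by integers. So $z$ has exactly two $x$-homogeneous
components. By Lemma~\ref{lem:extreme},
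\[
z=\varepsilon_-x^{a_-}M_-+\varepsilon_+x^{a_+}M_+.
\]
Expand $z$ in a seed $u$ containing $x=u_k$ and the variables of $M_-$. The
coefficient of $x^{a_-}$ is nonzero. If $a_-<0$, then it is divisible by
$(1+\widehat y_{k;u})^{-a_-}$, by Lemma~\ref{lem:slices}. Its width is at most
one, so $a_-\ge-1$. Similarly $a_+\ge-1$. Therefore
\begin{equation}\label{eq:xz}
xz=\varepsilon_-x^{a_-+1}M_-+\varepsilon_+x^{a_++1}M_+
\end{equation}
is an expansion in cluster monomials, without cancellation.

By symmetry, $xz$ is also an $S$-linear combination of cluster monomials from
clusters containing $z$. These are $z$-homogeneous. By
Corollary~\ref{cor:independent}, the two monomials in \eqref{eq:xz} are
$z$-homogeneous as well. By \eqref{eq:width}, every variable $y$ occurring in them
has $(z\Vert y)=0$. In particular $x$ does not occur, and
\[
xz=\varepsilon_-M_-+\varepsilon_+M_+.
\]

Let $y$ occur in $M_-$. It shares a cluster with $x$ and a cluster with $z$, so
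$xz$ is $y$-homogeneous. In a seed containing $y$, both summands on the right have
nonnegative coefficients by (a). Hence $M_+$ is $y$-homogeneous, and
$(y\Vert y')=0$ for every variable $y'$ of $M_+$. By (b), there is one seed $u$
containing $x=u_k$ and all variables of $M_-$ and $M_+$.

Apply Lemma~\ref{lem:slices} to $z$ and the exchange at $x$ in $u$. It gives
\[
\varepsilon_-M_-+\varepsilon_+M_+=Q\,(1+\widehat y_{k;u}),
\]
where $Q$ is a Laurent polynomial in $u$ free of $x$. The left-hand side has width
one, so $Q$ is $x$-homogeneous. Comparing lowest components gives
$Q=\varepsilon_-M_-$. Thus $z$ is the new variable $x'$ of $\mu_ku$ times a
Laurent monomial in the other variables. In particular, $(y\Vert z)=0$ for every
variable $y$ of $\mu_ku$. By (b), $z$ belongs to this cluster, and so $z=x'$.
\end{proof}

\end{document}
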